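# Kähler–Einstein fillings beyond the Moser–Trudinger threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Ω ⊂ ℂⁿ be a bounded smooth strongly pseudoconvex domain with nonzero reduced homology. We prove that Ω has a Kähler–Einstein filling with Ric ω = ω of any prescribed volume that is not an integer multiple of the volume of ℙⁿ. For n ≥ 2, the earlier existence theorems require the volume to be less than that of ℙⁿ. The main step is a compactness and mass quantization theorem, valid on every such domain whatever its topology.

## 1. Introduction

Throughout, Ω ⊂ ℂⁿ is a bounded, connected, smooth, strongly pseudoconvex domain. We write dV for Lebesgue measure normalized so that Ω has volume 1, and $dd^c=\frac{i}{2\pi}\partial\bar\partial$. For γ > 0 consider

$$
(dd^c\varphi)^n=\frac{e^{-\gamma\varphi}\,dV}{\int_\Omega e^{-\gamma\varphi}\,dV},\qquad \varphi|_{\partial\Omega}=0. \tag{MA$_\gamma$}
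$$

A *solution* is required to be smooth and strictly plurisubharmonic (psh) on $\bar\Omega$. The metric $\omega_{KE}=i\gamma\,\partial\bar\partial\varphi$ is then a *Kähler–Einstein filling*: it satisfies $\mathrm{Ric}\,\omega_{KE}=\omega_{KE}$, and its restriction to the Levi distribution is conformal to the Levi form. Its volume is $(\gamma/(n+1))^n$ times that of ℙⁿ with the same Einstein constant.

The equation is the Euler–Lagrange equation of

$$
F_\gamma(\varphi)=\gamma E(\varphi)+\log\int_\Omega e^{-\gamma\varphi}dV,\qquad E(\varphi)=\frac1{n+1}\int_\Omega\varphi\,(dd^c\varphi)^n .
$$

### Previous results

- Guedj, Kolev and Yeganefar [GKY, Theorem 1] solved (MA$_\gamma$) for γ = 1/2, in our normalization.
- Berman and Berndtsson [BB, Theorem 7.2 and Remark 7.3] obtained existence for all γ < n+1.
- C. Li [Li] showed that the ball has no solution for γ ≥ n+1. In particular, the larger range indicated in §6.2 of the 2011 version of [GKY] cannot hold for all domains.
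- Guedj–Trusiani [GT] and Darvas–Zhang [DZ] extended subcritical existence to isolated log terminal singularities.
- Lu and Phung [LP] proved uniqueness for small γ. Recently Chen–Ma [CM] and Deng–Wang–Wang–Zhou [DWWZ] classified all solutions on the ball and proved the endpoint Moser–Trudinger inequality.

For γ > n+1 the functional $F_\gamma$ is unbounded above, and I know of no general existence theorem in that range when n ≥ 2.

For n = 1 the equation is semilinear, and the supercritical theory is classical. See [NS, BM, LS] for quantization and [DJLW, CL, Dj] for existence.

### New results

Call γ *resonant* if $(\gamma/(n+1))^n$ is a positive integer.

**Theorem 1.** *Suppose $\tilde H_*(\Omega;\mathbb Z)\ne0$. Then (MA$_\gamma$) has a solution for every nonresonant γ > 0. If Ω is only assumed noncontractible, the same holds for every nonresonant $\gamma<2^{1/n}(n+1)$.*

The theorem applies, for example, to a thin tube around any embedded closed curve, or around any closed totally real submanifold of positive dimension. No symmetry is needed. By Li's result, the topological hypothesis cannot simply be dropped.

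**Theorem 2.** *Let Ω have arbitrary topology. Let $\varphi_j$ solve (MA$_{\gamma_j}$), with $\gamma_j\to\gamma\in(0,\infty)$. A subsequence converges in $C^\infty(\bar\Omega)$ to a solution of (MA$_\gamma$) in each of the following cases:*

*(a) γ < n+1;*

*(b) γ is nonresonant and $\sup_jF_{\gamma_j}(\varphi_j)<\infty$.*

Part (a) bounds all subcritical solutions, not only the maximizers of $F_\gamma$. The integrability estimates of [ACKPZ] give such a bound for γ < n. The threshold n+1 is sharp, as the radial solutions on the ball show. Part (b) says that blow-up with $F$ bounded above occurs only at integer multiples of the volume of ℙⁿ.

I make no claim at resonant values. Already for n = 1, existence at the first one depends on the shape of the domain [BL].

### Method and credit

The min–max scheme follows Ding–Jost–Li–Wang [DJLW] and Djadli–Malchiodi [DM], with Struwe's monotonicity trick [St]. We apply it to the free energy, as in Berman's formalism [Be], and use the Ricci iteration of [GKY] as the deformation.

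For Theorem 2 we pass to the Ricci-flat cone over the filling, which is Calabi's construction. It supplies n subharmonic functions. The last of these is, up to a constant, the logarithm of the auxiliary function used in [CM, DWWZ]. Together they produce an almost parallel frame, and integrality then follows from a form of Allard's strong constancy lemma [Al]. No classification of entire solutions is needed.

## 2. Preliminaries

Put N = n+1. Fix a defining function ρ of Ω that is strictly psh near $\bar\Omega$. Let $\mathcal T$ be the cone of psh functions in $C(\bar\Omega)$ that vanish on ∂Ω and have finite Monge–Ampère mass. Let $\mathcal P$ be the set of probability densities in $L^2(\Omega)$, with the $L^2$ topology.

Besides the comparison principle, we use the following known facts.

**(P1)** For $0\le f\in L^2$ there is a unique $\varphi_f\in\mathcal T$ with $(dd^c\varphi_f)^n=f\,dV$, and $\|\varphi_f-\varphi_g\|_\infty\le C\|f-g\|_2^{1/n}$ [CP]. If f is smooth and positive on $\bar\Omega$, then $\varphi_f\in C^\infty(\bar\Omega)$ [CKNS]. If two bounded psh functions have Monge–Ampère densities f and g, their sum has Monge–Ampère measure at least $(f^{1/n}+g^{1/n})^n dV$ [Di].

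**(P2)** E is concave on $\mathcal T$, and $E(\psi)\le E(\varphi)+\int(\psi-\varphi)(dd^c\varphi)^n$. Both follow by integration by parts.

**(P3)** For ε > 0 and every $v=\varphi_f$,
$$\log\int e^{-v}dV\le(1+\varepsilon)N^{-N}\int(-v)(dd^cv)^n+C_\varepsilon .$$
This is [BB, Theorem 1.5], extended from smooth functions by (P1).

**(P4)** For α < n, the integral $\int e^{-\alpha v}dV$ is uniformly bounded over all $v\in\mathcal T$ of mass at most 1 [ACKPZ].

**(P5)** Suppose all members of a compact family of psh functions have Lelong number zero at x, and let p > 0. Then the integrals of $e^{-pv}$ over some neighbourhood of x are uniformly bounded on the family. This is the uniform Skoda theorem [Ze].

**Lemma 3 (regularity).** *Let $\varphi\in\mathcal T$ satisfy (MA$_\gamma$) weakly, with γ ≤ M and |E(φ)| ≤ M. Then φ is a solution, and each of its $C^k(\bar\Omega)$ norms is bounded in terms of k, Ω and M.*

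*Proof.* Write $f=e^{-\gamma\varphi}/Z$ for the density. By (P3) and (P1), φ is uniformly bounded. Hence $C^{-1}\le f\le C$, and Λρ ≤ φ ≤ 0 for a uniform Λ. Extend φ by Λρ outside Ω. The extension is bounded and psh near $\bar\Omega$, so its gradient is bounded in $L^1$ on a smaller neighbourhood.

For small $y\in\mathbb C^n$ put
$$\varphi^y=\varphi(\cdot+y),\qquad \Omega_y=\Omega\cap(\Omega-y),\qquad s=\sup_{\Omega_y}|\varphi-\varphi^y|.$$
On $\partial\Omega_y$ we have $|\varphi-\varphi^y|\le C|y|$. Let $g=1_{\Omega_y}|f^{1/n}-f(\cdot+y)^{1/n}|^n$. By (P1) and comparison, $|\varphi-\varphi^y|\le C|y|+|\varphi_g|$ on $\Omega_y$. Therefore
$$s\le C|y|+C\|\varphi-\varphi^y\|_{L^{2n}(\Omega_y)}\le C|y|+Cs^{1-\frac1{2n}}|y|^{\frac1{2n}} .$$
So φ is uniformly Lipschitz.

Let $\psi_\varepsilon$ be mollifications of the extension. Put $f_\varepsilon=e^{-\gamma\psi_\varepsilon}/Z$ and $v=\varphi_{f_\varepsilon}$. Then v is smooth and tends uniformly to φ.

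The gradient estimate and the boundary second-derivative estimate of [CKNS] differentiate the equation only once. They bound $\sup_\Omega|\nabla v|$ and $\sup_{\partial\Omega}|D^2v|$ in terms of Ω and $\|\log f_\varepsilon\|_{C^1}$. Since $\psi_\varepsilon$ is psh, the Aubin–Yau inequality shows that $\log\operatorname{tr}(v_{i\bar j})+\gamma\psi_\varepsilon$ is subharmonic for $dd^cv$, as in [GKY, §4.2]. Hence $C^{-1}\le(v_{i\bar j})\le C$.

On this range of Hessians, log det agrees with a concave uniformly elliptic operator (cf. [Wa]). The global Evans–Krylov estimate with Hölder right-hand side [Sa] gives a uniform $C^{2,\alpha}(\bar\Omega)$ bound. Let ε → 0 and apply Schauder theory to φ. ∎

The next lemma localizes (P3) and (P4).

**Lemma 4.** *Let $K\subset\bar\Omega$ be compact, let U ⊃ K be open in ℂⁿ, and let p, ε > 0. There is a constant C such that for all $f\in\mathcal P$:*

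*(a)* $\displaystyle\log\int_Ke^{-p\varphi_f}dV\le(1+\varepsilon)(p/N)^N\int_{U\cap\Omega}(-\varphi_f)f\,dV+C$;

*(b)* $\displaystyle\int_Ke^{-p\varphi_f}dV\le C$ *whenever* $\displaystyle\int_{U\cap\Omega}f\,dV\le \Big(\frac n{4p}\Big)^n$.

*Proof.* Let φ′ and φ″ be the potentials of $1_Uf$ and $1_{\Omega\setminus U}f$. By comparison, $\varphi'+\varphi''\le\varphi_f\le\varphi'$. We claim that $\int_Ke^{-q\varphi''}dV\le C_q$ for every q > 0.

Fix x ∈ K and a ball $B=B(x,R)\supset\bar\Omega$. Let v solve $(dd^cv)^n=1_{\Omega\setminus U}f\,dV$ in B with zero boundary values. Then v ≤ φ″ on Ω. Put $g_s=\max(\log(|z-x|^2/R^2),-s)$. Integrating by parts n times and using $dd^c(-v)^k\ge-k(-v)^{k-1}dd^cv$ gives Błocki's inequality [Bł]:
$$\int_B(-v)^n(dd^cg_s)^n\le n!\,s^{n-1}\int_B(-g_s)(dd^cv)^n\le Cs^{n-1}.$$
The last bound holds because $(dd^cv)^n$ has mass at most 1 and vanishes on U.

The measure $(dd^cg_s)^n$ is the uniform probability measure on the sphere $|z-x|=Re^{-s/2}$. So the mean of v on that sphere is at least $-Cs^{1-1/n}$. The functions v therefore lie in a compact family with zero Lelong numbers at x. Now (P5) and a finite covering of K prove the claim.

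By Hölder's inequality, for every q > 1,
$$\int_Ke^{-p\varphi_f}dV\le C_q\Big(\int_\Omega e^{-qp\varphi'}dV\Big)^{1/q}.$$
For (a), take q close to 1 and use (P3) with $-\varphi'\le-\varphi_f$. For (b), take q = 2 and use (P4). ∎

## 3. A boundary estimate

In §§3–5, φ is a solution and γ lies in a fixed compact interval $[\gamma_0,\gamma_1]\subset(0,\infty)$. Constants depend only on Ω and this interval. Put
$$u=\gamma\varphi,\quad m=\gamma^n,\quad\omega=dd^cu,\quad L=\log\int e^{-u}dV\ge0,$$
$$\mu=e^{-u-L}dV=\omega^n/m,\quad I=\int(-u)\,d\mu,\quad\ell=\log(2+I).$$
Then $F:=F_\gamma(\varphi)=L-I/N$ and $|E(\varphi)|=I/(N\gamma)$. By Lemma 3, Theorem 2 reduces to bounding I.

Write $\Delta g=u^{i\bar j}g_{i\bar j}$ and $|\partial g|^2=u^{i\bar j}g_ig_{\bar j}$. Write u = hρ, with h smooth and positive on $\bar\Omega$. Let σ be the positive smooth measure $d^c\rho\wedge(dd^c\rho)^{n-1}$ on ∂Ω. Then $d^cu\wedge\omega^{n-1}=h^n\sigma$ on ∂Ω.

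For $g\in C^\infty(\bar\Omega)$ and t ≤ 0, set
$$M_g(t)=\int_{\{u<t\}}\Big(g+\frac{t-u}{n}\Delta g\Big)d\mu .$$
At regular values t, Green's formula gives
$$m\,M_g(t)=\int_{\{u=t\}}g\,d^cu\wedge\omega^{n-1}. \tag{1}$$
In particular $\int_{\partial\Omega}h^n\sigma=m$.

Let X be the real part of a polynomial holomorphic vector field, and take g = Xu. Since u = 0 on ∂Ω,
$$0=\int_\Omega\mathcal L_X(u\,\omega^n)=m\int(g+u\Delta g)\,d\mu.$$
Combining this with (1) at t = 0 gives a Pohozaev identity (cf. [Li]):
$$\int_{\partial\Omega}(X\rho)\,h^{N}\sigma=\frac{Nm}{n}\int Xu\,d\mu=\frac{Nm}{n}e^{-L}\int(e^{-u}-1)\operatorname{div}X\,dV\le C_X. \tag{2}$$

In general no such X points outward along all of ∂Ω. The next proof needs this at only finitely many points.

**Proposition 5.** $\displaystyle\int_{\partial\Omega}h^{N}\sigma\le C(1+I)$.

*Proof.* It suffices to show that every sequence of solutions has a subsequence along which such a bound holds. Pass to a subsequence along which the measures μ converge weakly on $\bar\Omega$. Let S be the finite set of atoms of the limit that have mass at least $(n/(8\gamma_1))^n$. By Lemma 4(b) with $p=2\gamma_1$, the functions $e^{-u}$ are bounded in $L^2$ on each compact subset of $\bar\Omega\setminus S$.

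By polynomial interpolation, choose X with Xρ > 1 on S ∩ ∂Ω. Choose a smooth χ: ℂⁿ → [0,1], equal to 1 near S, such that Xρ ≥ 1 on ∂Ω ∩ supp χ. By (2), it suffices to bound $\int h^N\sigma$ over ∂Ω ∩ {χ = 0}.

Fix Λ so that ψ = Λρ − χ is strictly psh on $\bar\Omega$. For s > 0 let
$$Z_s=\{z\in\partial\Omega:\ \chi=0,\ h\ge s\Lambda\}.$$
Choose a smooth χ′ ≥ 0 on ℂⁿ with zero set exactly $Z_s$, so small in $C^2(\bar\Omega)$ that v = sψ − χ′ is psh. On ∂Ω we have v ≤ u, with equality exactly on $Z_s$.

Let $\Xi=\sum_{i=0}^{n-1}\omega^i\wedge(dd^cv)^{n-1-i}$. For smooth nondecreasing ϑ ≥ 0, Stokes' theorem gives
$$\int_\Omega\vartheta(v-u)\,\omega^n\ge\int_\Omega\vartheta(v-u)\,dd^c(u-v)\wedge\Xi\ge\int_{\partial\Omega}\vartheta(v-u)\,d^c(u-v)\wedge\Xi .$$

The nonnegative function sχ + χ′ vanishes on $Z_s$, hence so does its differential. The pullback of $dd^c(s\chi+\chi')$ to ∂Ω therefore vanishes almost everywhere on $Z_s$. Consequently $d^c(u-v)\wedge\Xi=(h^n-(s\Lambda)^n)\sigma$ almost everywhere on $Z_s$.

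Let ϑ decrease to $1_{[0,\infty)}$. We obtain
$$\int_{\partial\Omega\cap\{\chi=0\}}\big(h^n-(s\Lambda)^n\big)_+\,\sigma\le m\,\mu(\{u\le s\psi\}).$$
Integration over s ∈ (0,∞) yields
$$\frac n{N\Lambda}\int_{\partial\Omega\cap\{\chi=0\}}h^N\sigma\le m\int\frac u\psi\,d\mu\le mI+\frac m\Lambda\int_{\{\chi<1\}}\frac u\rho\,e^{-u}dV\le mI+C\Big\|\frac u\rho\Big\|_2 .$$
Finally, Hardy's inequality and the concavity and homogeneity of E give
$$\|u/\rho\|_2^2\le C\|\nabla u\|_2^2\le C\int(-u)\,\omega\wedge(dd^c\rho)^{n-1}\le C|E(u+\rho)|\le C(1+I).\qquad∎$$

## 4. The Ricci-flat cone

Put $w=e^{u/N}$ and
$$Y=\{\zeta\in\mathbb C^N:\ \zeta_N\ne0,\ z:=(\zeta_1,\dots,\zeta_n)/\zeta_N\in\Omega\},\qquad r^2=|\zeta_N|^2w(z).$$
Let $H=(\partial^2r^2/\partial\zeta_p\partial\bar\zeta_q)$. This matrix is invariant under ζ ↦ cζ for c ∈ ℂ*, so it depends only on z. Its upper left n×n block is $(w_{i\bar j})$.

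In the coordinates $(z,\zeta_N)$, the last diagonal entry of the complex Hessian of r² is w, and its Schur complement is $r^2u_{i\bar j}/N$. The change of coordinates has Jacobian $\zeta_N^n$. Hence H is positive definite, and
$$\det H=N^{-n}e^u\det(u_{i\bar j})$$
is constant. So $\frac i2\partial\bar\partial r^2$ is a Ricci-flat Kähler metric on Y. On functions of z, its complex Laplacian is $Nr^{-2}\Delta$.

Integrating in $\zeta_N$ gives, for functions a(r) and η(z),
$$\int_Ya(r)\,\eta(z)\,d\mathrm{vol}=\frac m{N^n}\int_{\mathbb C^N}a(|y|)\,dy\int_\Omega\eta\,d\mu, \tag{3}$$
where dy is standard Lebesgue measure.

Let $e_1,\dots,e_N$ be the unitary frame obtained from $\partial_{\zeta_1},\dots,\partial_{\zeta_N}$ by Gram–Schmidt. Write $\nabla e_p=\sum_qA_{qp}e_q$. The skew-Hermitian matrix A is pulled back from Ω, so $\alpha:=r|A|$ is a function of z. Define
$$b_k=\log\det(H_{p\bar q})_{p,q\le k},\qquad 1\le k\le N.$$
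Note that $b_N$ is constant.

**Lemma 6.** *We have $\Delta b_k\ge0$ and*
$$\alpha^2\le C\sum_{k=1}^n\big(\Delta b_k+|\partial b_k|^2\big).$$
*Moreover, there is a smooth map $\Theta:Y\to\mathbb C^N$ such that*
$$|\Theta|=r,\qquad d\Theta=\theta-A\Theta,$$
*where $\theta:TY\to\mathbb C^N$ is the coframe dual to $(e_p)$, an isometry on each tangent space.*

*Proof.* The section $s_k=\partial_{\zeta_1}\wedge\dots\wedge\partial_{\zeta_k}$ is holomorphic and equals $e^{b_k/2}e_1\wedge\dots\wedge e_k$. Since the metric is Ricci-flat, the Bochner formula for $\log|s_k|^2$ has no curvature term:
$$Nr^{-2}\Delta b_k=\frac{|(\nabla s_k)^\perp|^2}{|s_k|^2}=\sum_{p\le k<q}|A_{qp}|^2 .$$
Here ⊥ denotes the component orthogonal to $s_k$. This proves subharmonicity and controls the off-diagonal entries of A. The diagonal entries are controlled by
$$\sum_{p\le k}A_{pp}=\tfrac12(\partial-\bar\partial)b_k.$$

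Let $\mathcal E=\sum\zeta_p\partial_{\zeta_p}$. Homogeneity gives $|\mathcal E|=r$ and $\mathcal EH=0$. The second identity says that the Christoffel symbols contract to zero with $\mathcal E$, so $\nabla\mathcal E=\mathrm{id}$. Define Θ by $\mathcal E=\sum\Theta_pe_p$. ∎

## 5. Proof of Theorem 2

### Step 1: logarithmic bounds, and part (a)

Put
$$D=\det(w_{i\bar j})=e^{b_n},\qquad \tau=\operatorname{tr}(w_{i\bar j}),\qquad g_0=\log(1+D),\qquad g_1=\log(1+\tau).$$
By Lemma 6, applied also after permuting coordinates, $b_n$ and every $\log w_{i\bar i}$ are Δ-subharmonic. Hence so are $g_0$ and $g_1$.

Let $\nu=m^{-1}1_{\{u>-1\}}\,du\wedge d^cu\wedge\omega^{n-1}$. If g ≥ 0 and Δg ≥ 0, then $M_g$ is nondecreasing. By (1) and the coarea formula,
$$M_g(-1)\le\int g\,d\nu=\int_{-1}^0M_g(t)\,dt\le M_g(0). \tag{4}$$
In particular ν has mass at most 1.

The form
$$(dd^cw)^n=(w/N)^n\Big(\omega^n+\frac nN\,du\wedge d^cu\wedge\omega^{n-1}\Big)$$
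is a fixed multiple of $D\,dV$. With $x:=-u/N-L$, this gives
$$b_n\ge x-C,\qquad\nu\le CD\,dV,\qquad D\le C(1+h^N)\ \text{ on }\partial\Omega. \tag{5}$$

Apply Jensen's inequality for the probability measure $h^n\sigma/m$, and then Proposition 5:
$$\int g_0\,d\mu\le M_{g_0}(0)=\frac1m\int_{\partial\Omega}g_0h^n\sigma\le C+N\log\Big(1+\frac1m\int_{\partial\Omega}h^N\sigma\Big)\le C\ell. \tag{6}$$
Since $x\le g_0+C$ and $\int x\,d\mu=-F$, we conclude that every solution satisfies
$$F\ge-C\log(2+I). \tag{7}$$

On the other hand, (P3) gives
$$F\le-\frac IN\big(1-(1+\varepsilon)(\gamma/N)^n\big)+C_\varepsilon.$$
If $\gamma_1<N$, these two inequalities bound I. This proves (a).

For (b) we also need to control $g_1$. The divergence theorem gives $\int\tau\,dV\le C\int_{\partial\Omega}h\,\sigma\le C$. We have $g_1\le g_0+(1+\tau)/(1+D)$, so (4)–(6) give
$$\int_{\{u<-1\}}g_1\,d\mu\le\int g_1\,d\nu\le C\ell+C\int(1+\tau)\,dV\le C\ell. \tag{8}$$

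### Step 2: the frame is almost parallel

Suppose now that F ≤ C and I → ∞ along a sequence; we omit the index. We must show that $\lim m/N^n$ is an integer.

We have $\int x_+\,d\mu\le C\ell$ and $\int x\,d\mu=-F\ge-C$. Hence $\int|x|\,d\mu\le C\ell$. Also F = O(ℓ) by (7), so
$$-u=N(x+L)=I+Nx+O(\ell).$$
The Hadamard–Fischer determinant inequalities and (5) give
$$x-C-ng_1\le b_k\le ng_1\qquad(1\le k\le n).$$

Put $\kappa=I^{1/4}$ and
$$Q=\{u\le-I/2,\ \max_{k\le n}|b_k|\le\kappa\},\qquad Q'=\{u\le-I/4,\ \max_{k\le n}|b_k|\le2\kappa\}.$$
The preceding estimates, (8) and Markov's inequality show that μ(Q) → 1.

Apply (4) to the nonnegative subharmonic function $g=\kappa\log(1+e^{b_k/\kappa})$. Since $g\le\kappa+ng_1$, (8) gives $M_g(-1)\le C\kappa$. On Q′ and for large I we have
$$-1-u\ge I/8,\qquad \Delta b_k+|\partial b_k|^2\le C\kappa\,\Delta g.$$
Therefore
$$\int_{Q'}\big(\Delta b_k+|\partial b_k|^2\big)\,d\mu\le C\kappa^2/I=CI^{-1/2}. \tag{9}$$

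Multiplying fixed cutoff functions of u/I and of the $b_k/\kappa$, we obtain a smooth η: Ω → [0,1] that equals 1 on Q and is supported in the compact set Q′. Integration by parts gives $\int|\partial u|^2d\mu=nI$. So (9) and Lemma 6 yield
$$\int|\partial\eta|^2d\mu+\int_{Q'}\alpha^2\,d\mu\le CI^{-1/2}. \tag{10}$$
In particular, the set $Q_0=Q\cap\{\alpha\le I^{-1/8}\}$ satisfies $\mu(Q_0)\to1$.

### Step 3: counting preimages

Let $\mathcal D=\{1<|y|<2\}\subset\mathbb C^N=\mathbb R^{2N}$. For $y\in\mathcal D$, let $\mathcal N(y)$ be the number of points of $\Theta^{-1}(y)$ lying over $Q_0$.

By Lemma 6, the Jacobian of Θ tends uniformly to 1 over $Q_0$. The area formula and (3) show that $\mathcal N$ is bounded in $L^1(\mathcal D)$, and that
$$\int\phi\,\mathcal N\,dy=\int_Y\eta\,(\phi\circ\Theta)\,d\mathrm{vol}+o(1)\|\phi\|_\infty \tag{11}$$
uniformly in $\phi\in C_c(\mathcal D)$.

Let $V_1,\dots,V_{2N}$ be the real orthonormal frame that θ maps to the standard basis. Then $|\operatorname{div}V_i|\le C|A|$. For $\phi\in C_c^\infty(\mathcal D)$, the vector field $\eta\,(\phi\circ\Theta)V_i$ has compact support in Y, so its divergence integrates to zero. Using $d\Theta=\theta-A\Theta$ and (3), we get
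$$\Big|\int_Y\eta\,(\partial_i\phi)\circ\Theta\,d\mathrm{vol}\Big|\le C\|\phi\|_{C^1}\int(\eta\alpha+|\partial\eta|)\,d\mu .$$
With (10) and (11), this gives
$$\Big|\int\mathcal N\,\partial_i\phi\,dy\Big|\le o(1)\|\phi\|_{C^1}. \tag{12}$$

After passing to a subsequence, $\mathcal N$ therefore converges weakly, as a measure on $\mathcal D$, to a constant c. Testing (11) with a radial φ and using (3) shows that $c=\lim m/N^n$.

### Step 4: the constant c is an integer

This step is the argument of Allard's strong constancy lemma. By (12) and the Hahn–Banach theorem,
$$\partial_i\mathcal N=\sum_l\partial_lR_{il}+R_i,$$
where the measures $R_{il}$ and $R_i$ have total variation o(1).

Take $\beta\in C_c^\infty(\mathcal D)$ equal to 1 on some ball, and put $v=\beta(\mathcal N-c)$. Then
$$\partial_iv=\sum_l\partial_l(\beta R_{il})+S_i,$$
where the measures $S_i$ have bounded total variation, are supported in a fixed compact set, and tend weakly to zero. Convolve with a mollifier so narrow that v changes by o(1) in $L^1$. We may then assume that v, $\beta R_{il}$ and $S_i$ are smooth.

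Let Γ be the fundamental solution of the Euclidean Laplacian. Then
$$v=\sum_{i,l}\partial_i\partial_l\Gamma*(\beta R_{il})+\sum_i\partial_i\Gamma*S_i .$$
The first sum tends to zero in measure, by the Calderón–Zygmund weak (1,1) inequality. The second tends to zero in $L^1_{loc}$, because $\partial_i\Gamma$ is an $L^1_{loc}$ limit of continuous kernels.

Thus $\mathcal N\to c$ in measure on a ball. Since $\mathcal N$ is integer valued almost everywhere, c is an integer. So the limit of the γ's is resonant, which proves (b). ∎

## 6. Proof of Theorem 1

For γ < N the result is [BB, Theorem 7.2] together with Lemma 3. So fix k ≥ 1 and
$$Nk^{1/n}<\gamma_0<\gamma_1<N(k+1)^{1/n}.$$
It suffices to solve the equation for every $\gamma\in(\gamma_0,\gamma_1)$.

### 6.1 The free energy

For $f\in\mathcal P$ define
$$J(f)=\frac nN\int(-\varphi_f)f\,dV=\sup_{\psi\in\mathcal T}\Big(E(\psi)-\int\psi f\,dV\Big)\ge0. \tag{13}$$
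The second equality follows from (P2), and the supremum is attained at $\psi=\varphi_f$. Put
$$G_\gamma(f)=\gamma J(f)-\int f\log f\,dV,\qquad T_\gamma f=\frac{e^{-\gamma\varphi_f}}{\int e^{-\gamma\varphi_f}dV},\qquad R_\gamma(f)=\int f\log\frac f{T_\gamma f}\,dV .$$
All three are continuous on $\mathcal P$, by (P1). Also $R_\gamma(f)\ge0$, with equality exactly when $f=T_\gamma f$, that is, when $\varphi_f$ satisfies (MA$_\gamma$) weakly.

By (13), for $f,g\in\mathcal P$,
$$G_\gamma(g)\ge F_\gamma(\varphi_f)-\int g\log\frac g{T_\gamma f}\,dV,$$
with equality when g = f. Since relative entropy is convex, we get for 0 ≤ t ≤ 1
$$F_\gamma(\varphi_f)=G_\gamma(f)+R_\gamma(f),\qquad G_\gamma\big((1-t)f+tT_\gamma f\big)\ge G_\gamma(f)+tR_\gamma(f). \tag{14}$$

### 6.2 Barycenters

For a compact space X, let $B_k(X)$ be the space of probability measures supported on at most k points of X, with the weak topology. Choose δ > 0 so small that $\Omega_0=\{\rho\le-\delta\}$ is a deformation retract of Ω and a retract of a neighbourhood $\Omega_1$ of $\bar\Omega$.

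**Lemma 7.** *Under the hypotheses of Theorem 1, $B_k(\Omega_0)$ is not contractible.*

*Proof.* For k = 1 we have $B_1(\Omega_0)=\Omega_0$. This covers the second assertion of Theorem 1.

Suppose $\tilde H_*(\Omega;\mathbb Z)\ne0$. Then there are a field $\mathbb F$ and d ≥ 1 with $H_d(\Omega_0;\mathbb F)\ne0$, such that d is odd or $\mathbb F=\mathbb F_2$. Indeed, a free summand gives a class mod 2, and p-torsion gives classes mod p in two consecutive degrees.

By [KK, Theorems 1.1 and 1.3], the suspension of $B_k(\Omega_0)$ is homotopy equivalent to $W^{\wedge k}/\mathfrak S_k$, where W is the suspension of $\Omega_0$. By Dold's theorem [Do], the $\mathbb F$-homology of this quotient depends only on $\tilde H_*(W;\mathbb F)$. We may therefore replace W by a wedge of spheres, one of which is $S^{d+1}$.

The quotient then retracts onto $(S^{d+1})^{\wedge k}/\mathfrak S_k$, the one-point compactification of $(\mathbb R^{d+1})^k/\mathfrak S_k$. Its singular set has codimension at least d+1 ≥ 2, and its regular part is orientable when d is odd. So it has a nonzero fundamental class over $\mathbb F$. ∎

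**Lemma 8.** *There are an open neighbourhood $\mathcal U$ of $B_k(\bar\Omega)$ in the space of probability measures on $\bar\Omega$, a continuous map $\Psi:\mathcal U\to B_k(\Omega_0)$ that is the identity on $B_k(\Omega_0)$, and a constant $C_0$, such that*
$$G_{\gamma_1}(f)>C_0\quad\Longrightarrow\quad(T_{\gamma_1}f)\,dV\in\mathcal U.$$

*Proof.* Choose a finite union of closed cubes P with $\bar\Omega\subset P\subset\Omega_1$. By polynomial interpolation, the moments of degree at most 2k embed $B_k(P)$ into a Euclidean space. The image is compact and semialgebraic, hence triangulable, hence a retract of an open set O. Let $\mathcal U$ consist of the probability measures on $\bar\Omega$ whose moments lie in O. Define Ψ by retracting to $B_k(P)$ and pushing forward by the retraction $\Omega_1\to\Omega_0$.

Suppose no $C_0$ works. Then there are $f_j$ with $G_{\gamma_1}(f_j)\to\infty$ such that $(T_{\gamma_1}f_j)dV$ converges to a measure whose support contains k+1 distinct points. Choose disjoint open balls $U_0,\dots,U_k$ centred at these points. Let $K_i$ be the intersection of $\bar\Omega$ with a smaller concentric closed ball. For large j, each $K_i$ carries a fixed positive fraction of $\int e^{-\gamma_1\varphi_{f_j}}dV$.

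Put $e_j=\int(-\varphi_{f_j})f_j\,dV$. Some $U_i$ carries at most $e_j/(k+1)$ of this integral. Lemma 4(a) for that i, together with (14), gives
$$G_{\gamma_1}(f_j)\le F_{\gamma_1}(\varphi_{f_j})\le\frac{\gamma_1e_j}N\Big(\frac{(1+\varepsilon)(\gamma_1/N)^n}{k+1}-1\Big)+C.$$
For small ε the bracket is negative, which is a contradiction. ∎

### 6.3 Test densities

Let ε > 0 be small and put λ = log(1/ε²). Write $\beta\in B_k(\Omega_0)$ as $\sum_{i=1}^kt_i\delta_{x_i}$ with all $t_i>0$, allowing repeated points. Let $f_i$ be the uniform probability density on $B(x_i,\varepsilon)$, and put $f_\beta=\sum t_if_i$. The map $\beta\mapsto f_\beta\in\mathcal P$ is well defined and continuous, and
$$\int f_\beta\log f_\beta\,dV\le n\lambda+C.$$

Let $v_i$ equal $\log|z-x_i|^2$ outside $B(x_i,\varepsilon)$ and $|z-x_i|^2/\varepsilon^2-1-\lambda$ inside it. Then $v_i$ is psh and $(dd^cv_i)^n=f_i\,dV$. By comparison, $|\varphi_{f_i}-v_i|\le C$.

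The function $\psi=\max(\varphi_{\sum f_i},-\lambda)$ has Monge–Ampère mass k, so E(ψ) ≥ −kλ/N. Since $\varphi_{\sum f_i}\le\varphi_{f_i}$ for each i, we also have ψ ≤ −λ + C on the support of $f_\beta$. Testing (13) with $k^{-1/n}\psi$ gives $J(f_\beta)\ge\frac nNk^{-1/n}\lambda-C$. Thus, uniformly in β,
$$G_{\gamma_0}(f_\beta)\ge n\lambda\Big(\frac{\gamma_0}{Nk^{1/n}}-1\Big)-C\longrightarrow\infty\qquad(\varepsilon\to0).$$

By (14), the integral $\int e^{-\gamma_1\varphi_{f_\beta}}dV$ also tends to infinity uniformly. On the other hand, $\varphi_{f_\beta}\ge\sum\varphi_{f_i}$ is uniformly bounded at any fixed positive distance from supp β. So $T_{\gamma_1}f_\beta$ concentrates near supp β, uniformly in β.

We can therefore fix ε so small that for every $\beta\in B_k(\Omega_0)$:

- $G_{\gamma_0}(f_\beta)\ge C_0+1$;
- the segment from β to $(T_{\gamma_1}f_\beta)dV$ lies in $\mathcal U$.

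By the second property, the map $\beta\mapsto\Psi\big((T_{\gamma_1}f_\beta)dV\big)$ is homotopic to the identity of $B_k(\Omega_0)$.

### 6.4 Min–max

Let $\mathcal C$ be the cone over $B_k(\Omega_0)$. Let $\mathcal A$ be the set of continuous maps $\xi:\mathcal C\to\mathcal P$ that equal $\beta\mapsto f_\beta$ on the base. It is nonempty because $\mathcal P$ is convex. For $\gamma\in[\gamma_0,\gamma_1]$ set
$$c(\gamma)=\sup_{\xi\in\mathcal A}\ \min_{\mathcal C}\ G_\gamma\circ\xi .$$

This function is nondecreasing, since J ≥ 0. Also $c(\gamma_1)\le C_0$. Otherwise, by Lemma 8, the map $\Psi\circ T_{\gamma_1}\circ\xi$ would be defined on all of $\mathcal C$ for some ξ. The identity of $B_k(\Omega_0)$ would then be null-homotopic, contradicting Lemma 7. Hence c is finite and differentiable almost everywhere.

**Lemma 9.** *If c is differentiable at $\gamma\in(\gamma_0,\gamma_1)$, then (MA$_\gamma$) has a solution φ with $F_\gamma(\varphi)=c(\gamma)$.*

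*Proof.* Drop the subscript γ from G, T and R, and write c = c(γ) and M = c′(γ) + 2. Choose $\delta_j\downarrow0$ and $\xi_j\in\mathcal A$ with
$$G_{\gamma-\delta_j}\circ\xi_j\ge c-M\delta_j.$$

Let ϑ: ℝ → [0,1] be continuous, equal to 1 on (−∞, c] and to 0 on [c+1, ∞). Define
$$\tilde Tf=f+\vartheta(G(f))\,(Tf-f).$$
This map is continuous and fixes every $f_\beta$. By (14) it does not decrease G.

Since $\tilde T\circ\tilde T\circ\xi_j\in\mathcal A$, some $f_j$ in the image of $\xi_j$ satisfies $G(\tilde T\tilde Tf_j)\le c$. Both applications of $\tilde T$ then coincide with T. Put $g_j=Tf_j$. By (14),
$$c-M\delta_j+\delta_jJ(f_j)\le G(f_j)\le G(g_j)\le G(g_j)+R(g_j)\le c .$$
Hence $J(f_j)\le M$, $G(g_j)\to c$ and $R(g_j)\to0$.

By (P3), the functions $e^{-\gamma\varphi_{f_j}}$ are bounded in $L^4$. The psh functions $\varphi_{f_j}$ are then bounded in $L^1$, so a subsequence converges almost everywhere. Along it, $g_j$ converges in $L^2$ to some $g\in\mathcal P$. By continuity, R(g) = 0 and G(g) = c. By Lemma 3 and (14), $\varphi_g$ is the required solution. ∎

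Finally, let $\gamma\in(\gamma_0,\gamma_1)$ be arbitrary. Choose a sequence of differentiability points of c tending to γ. At each of them, Lemma 9 gives a solution with $F\le C_0$. Since γ is nonresonant, Theorem 2(b) shows that a subsequence converges smoothly to a solution of (MA$_\gamma$). This proves Theorem 1. ∎
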